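\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\trace}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{Diag}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{problem}{Problem}

\begin{document}
\title{Almost commuting non-normal matrices, with an application to the hyperfinite factor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rosenthal (Amer.\ Math.\ Monthly \textbf{76} (1969) 925--926) asked whether two
contractions whose commutator is small in the normalised Frobenius norm must be
close to commuting matrices, uniformly in their size. This is known to hold when
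one of the two is normal. We prove it for arbitrary matrices, and for any number
of them, up to a bounded multiplicity: if $T_1,\ldots,T_d$ almost commute, then
$T_1\otimes 1_k,\ldots,T_d\otimes 1_k$ are close to commuting contractions, with
$k$ depending only on $d$ and on the accuracy. The approximants can be taken
simultaneously diagonalisable, and we show that in this form of the theorem a
multiplicity is necessary.

As an application, Rosenthal's question has a positive answer, with no
multiplicity, in the hyperfinite II$_1$ factor and in every McDuff factor. The
question for matrices with $k=1$ is not settled here.
\end{abstract}

\section{Small commutators with a Hermitian matrix}\label{sec:herm}

The normalised Frobenius norm of an $n\times n$ matrix $X$ is
$\|X\|_2=(\trace(X^*X)/n)^{1/2}$. A contraction is a matrix whose operator norm
$\|X\|$ is at most $1$. If $A$ is Hermitian with eigenvalues $a_i$, and $B$ has
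entries $b_{ij}$ in an orthonormal eigenbasis of $A$, then
\begin{equation}\label{eq:spread}
\|[A,B]\|_2^2=\frac1n\sum_{i,j}|a_i-a_j|^2\,|b_{ij}|^2 .
\end{equation}
A small commutator thus means that $B$ has little weight between distant
eigenvalues of $A$. This gives the following known result, versions of which can
be found in \cite{glebsky,fk,hs}.

\begin{lemma}\label{lem:herm}
Let $A$ and $B$ be contractions, with $A$ Hermitian, and let
$\delta=\|[A,B]\|_2$. There are commuting contractions $A'$ and $B'$ with
$\|A-A'\|_2\le\delta^{1/3}$ and $\|B-B'\|_2\le\delta^{1/3}$.
\end{lemma}

\begin{proof}
Assume $\delta>0$. Cut the real line into intervals of length $h=\delta^{1/3}$,
with a uniformly random offset. Obtain $A'$ by replacing all eigenvalues in an
interval by one of them. Obtain $B'$ by deleting $b_{ij}$ whenever $a_i$ and
$a_j$ lie in different intervals. These are commuting contractions, and
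$\|A-A'\|\le h$. The entry $b_{ij}$ is deleted with probability at most
$|a_i-a_j|/h$. By (\ref{eq:spread}) and the Cauchy--Schwarz inequality, the
expectation of $\|B-B'\|_2^2$ is at most $\delta\|B\|_2/h\le\delta^{2/3}$.
\end{proof}

The proof depends on the orthogonality of the spectral subspaces of $A$. Without
normality one can still cut the spectrum into pieces of diameter $\rho$, but the
corresponding subspaces are oblique. The error made on each piece is then
multiplied by a condition number that may grow much faster than $1/\rho$.

In this paper we overcome this by working with $k$ copies of the matrices. The
extra room allows an error that is exponentially small in $k$, and so beats any
fixed condition number. Section \ref{sec:converse} describes the problem and
states the results. Section \ref{sec:inter} turns approximate intertwiners into
commuting approximants. Such intertwiners are constructed in section
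\ref{sec:exact}, and the main theorem is deduced in section \ref{sec:almost}.
Section \ref{sec:mult} shows when the multiplicity is needed and when it can be
dropped.

\section{Notations}\label{sec:not}

A \emph{finite factor} $\cM$ is either a matrix algebra $\M_n$ or a II$_1$
factor. Its normalised trace is $\tau$, and $\|X\|_2=\tau(X^*X)^{1/2}$. The proof
for matrices passes through II$_1$ factors, so we treat both together. We write
$|X|=(X^*X)^{1/2}$, and $\chi_\Omega(|X|)$ for its spectral projections. A
projection is called invariant under an operator if its range is.

The following standard facts replace dimension counts.
\begin{itemize}
\item[(F1)] If $X_i\in\cM$ and $f_i\in\cM$ are projections, $1\le i\le r$, then
the projection onto $\bigcap_i\ker(f_iX_i)$ lies in $\cM$ and has trace at least
$1-\sum_i\tau(f_i)$.
\item[(F2)] Every $X\in\cM$ can be written as $U|X|$ with $U\in\cM$ unitary. In
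particular, $X$ is injective if it has dense range.
\item[(F3)] If $\|X\xi\|\ge\ell\|\xi\|$ on the range of a projection $g\in\cM$,
then $\tau(\chi_{[\ell,\infty)}(|X|))\ge\tau(g)$.
\end{itemize}

\begin{definition}
A tuple $X=(X_1,\ldots,X_d)$ in $\cM$ is \emph{diagonalisable}, with joint
eigenvalues the distinct points $\lambda_1,\ldots,\lambda_D\in\C^d$, if
$X_j=\sum_{a=1}^D\lambda_{aj}F_a$, where the $F_a\in\cM$ are non-zero idempotents
with $F_aF_b=0$ for $a\ne b$ and $\sum_aF_a=1$.
\end{definition}

Such a tuple commutes. Conjugation by $(\sum_aF_a^*F_a)^{1/2}$ makes all $F_a$
Hermitian, so for matrices this is the usual simultaneous diagonalisability. Each
$F_a$ is a polynomial in the $X_j$. Hence, if a projection $g$ is invariant under
all $X_j$, the tuple $(X_jg)_j$ is diagonalisable with at most $D+1$ joint
eigenvalues: use the idempotents $F_ag$ and $1-g$.

For commuting $R_1,\ldots,R_d$ and a multi-index $\alpha$ we put
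$R^\alpha=\prod_jR_j^{\alpha_j}$ and $|\alpha|=\sum_j\alpha_j$.

\section{Commutator bounds and their converse}\label{sec:converse}

B\"ottcher and Wenzel \cite{bw} found the sharp upper bound on the Frobenius norm
of the commutator of two arbitrary matrices. Audenaert \cite{aud} traced it to a
variance bound. His argument gives $\|[X,Y]\|_2\le2r_C(Y)\|X\|_2$, where
$r_C(Y)\le\|Y\|$ is the Cartesian radius of $Y$; see \cite{wa} for other Schatten
norms. Consequently, whenever $A'$ and $B'$ commute,
\[
\|[A,B]\|_2\le2r_C(B)\,\|A-A'\|_2+2r_C(A')\,\|B-B'\|_2 .
\]
This bound requires no normality and does not involve the size of the matrices.
The converse question is whether being close to a commuting pair is the only way
for a commutator to be small.

\begin{problem}[Rosenthal \cite{rosenthal}]\label{prob}
Given $\eps>0$, is there a $\delta>0$, independent of $n$, such that any two
contractions $A,B\in\M_n$ with $\|[A,B]\|_2\le\delta$ lie within $\eps$ of
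commuting matrices in the norm $\|\cdot\|_2$?
\end{problem}

For the operator norm the answer is yes for Hermitian pairs, by Lin's theorem
\cite{lin}, and no for unitary and for general pairs, by examples of Voiculescu
\cite{voi} and Choi \cite{choi}. For $\|\cdot\|_2$ the answer is yes for tuples
of Hermitian, unitary or normal matrices, and for pairs in which one matrix is
normal \cite{glebsky,fk,fs,hs}. Ioana \cite{ioana} showed that a variant fails:
if $A$ almost commutes with both $B$ and $B^*$, one cannot always perturb the
pair so that both relations hold exactly. We know of no earlier positive result
that covers arbitrary non-normal pairs.

Our main result covers all tuples, provided that each matrix is repeated a
bounded number of times.

\begin{theorem}\label{th:main}
For every $d\ge1$ and $\eps>0$ there are $\delta>0$ and integers $k_0$ and $D$
with the following property. Let $\cM$ be a finite factor, for instance $\M_n$
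with any $n$, and let $T_1,\ldots,T_d\in\cM$ be contractions with
\[
\|[T_i,T_j]\|_2\le\delta\qquad\text{for all }i,j.
\]
Then for every $k\ge k_0$ there are commuting contractions
$X_1,\ldots,X_d\in\cM\otimes\M_k$ with
\[
\|T_j\otimes1_k-X_j\|_2\le\eps\qquad\text{for all }j.
\]
The tuple $X$ can be chosen diagonalisable, with at most $D$ joint eigenvalues.
\end{theorem}

The operator norm analogue is false. The winding number that obstructs
Voiculescu's example \cite{el} is only multiplied by $k$ when the matrices are
repeated.

The last sentence of the theorem is of interest even when $\delta=0$. Every
commuting pair of matrices is a limit of diagonalisable pairs \cite{mt}, but this
fails for longer tuples; see \cite{gur}. Our second result shows that this
failure persists in $\|\cdot\|_2$, uniformly in the size.

\begin{theorem}\label{th:lower}
Let $d>4k^2$. There is an $\eps>0$ such that, for all large even $n$, there are
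commuting contractions $T_1,\ldots,T_d\in\M_n$ with
$\max_j\|T_j\otimes1_k-X_j\|_2\ge\eps$ for every diagonalisable tuple $X$ in
$\M_{nk}$.
\end{theorem}

So Theorem \ref{th:main}, as stated, is false with $k=1$ for $d\ge5$, and $k_0$
cannot be bounded independently of $d$ and $\eps$. Theorem \ref{th:lower} says
nothing against Problem \ref{prob} itself, which we leave open. The constants in
Theorem \ref{th:main} come from a compactness argument and are not explicit.

\section{Approximate intertwiners}\label{sec:inter}

Suppose that $Y\Phi$ is close to $\Phi X$. Then $Y$ need not be close to
$\Phi X\Phi^{-1}$, because a few small singular values of $\Phi$ can make the
latter huge. We show that it suffices for the error to be small compared with
\emph{most} singular values of $\Phi$. The proof changes the inner product, in
the spirit of Rota's theorem \cite{rota}.

\begin{lemma}\label{lem:inter}
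Let $X_j$, $Y_j$ $(1\le j\le d)$ and $\Phi$ belong to a finite factor, with
$\|X_j\|,\|Y_j\|\le c$. Let $\ell>0$, $\kappa\ge0$ and $0<\gamma\le1$, and assume
that
\[
\|Y_j\Phi-\Phi X_j\|\le\gamma^2\ell\quad\text{for all }j,\qquad
\tau\big(\chi_{[\ell,\infty)}(|\Phi|)\big)\ge1-\kappa .
\]
Then there is an invertible $W$ in the factor such that, for all $j$,
\[
\|WX_jW^{-1}\|\le c+\gamma,\qquad
\|Y_j-WX_jW^{-1}\|_2\le\gamma+(2c+\gamma)(\sqrt\kappa+\gamma).
\]
\end{lemma}

\begin{proof}
Put $\beta=\gamma\ell$ and $G=(\Phi^*\Phi+\beta^2)^{1/2}$, so that
$\|G\xi\|^2=\|\Phi\xi\|^2+\beta^2\|\xi\|^2$. We have
\[
\|\Phi X_j\xi\|\le c\|\Phi\xi\|+\gamma\beta\|\xi\|,\qquad
\beta\|X_j\xi\|\le c\beta\|\xi\| .
\]
By the triangle inequality in the Euclidean plane,
\[
\|GX_j\xi\|\le c\|G\xi\|+\gamma\beta\|\xi\|\le(c+\gamma)\|G\xi\| .
\]
Thus $\tilde X_j=GX_jG^{-1}$ has norm at most $c+\gamma$.

Let $J=\Phi G^{-1}$. Since $\|G^{-1}\|\le1/\beta$,
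\[
\|Y_jJ-J\tilde X_j\|=\|(Y_j\Phi-\Phi X_j)G^{-1}\|\le\gamma .
\]
Write $J=U|J|$ with $U$ unitary. Here $|J|=|\Phi|(|\Phi|^2+\beta^2)^{-1/2}$ is a
positive contraction. On the spectral subspace where $|\Phi|\ge\ell$ it is at
least $(1+\gamma^2)^{-1/2}\ge1-\gamma$. Hence
$\|U-J\|_2=\|1-|J|\,\|_2\le\sqrt\kappa+\gamma$, and
\[
\|Y_jU-U\tilde X_j\|_2\le\gamma+(2c+\gamma)(\sqrt\kappa+\gamma).
\]
Take $W=UG$.
\end{proof}

\section{Commuting operators in a finite factor}\label{sec:exact}

The core of the paper is the following statement about exactly commuting
operators.

\begin{theorem}\label{th:exact}
Let $T_1,\ldots,T_d$ be commuting contractions in a finite factor $\cM$, and let
$\eps>0$. There are an integer $K$ and a diagonalisable tuple of contractions
$X_1,\ldots,X_d\in\cM\otimes\M_K$ with $\|T_j\otimes1_K-X_j\|_2\le\eps$ for all
$j$.
\end{theorem}

We first split the tuple, by an oblique change of basis, into a normal part and
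a part whose powers decay quickly. We then remove the second part using the
factor $\M_K$.

\subsection{Splitting the spectrum}

Every $T\in\cM$ has a Brown measure $\mu_T$ \cite{brown}. It is a probability
measure supported on the spectrum of $T$, and for a matrix it is the eigenvalue
distribution. Suppose that $p\ne0$ is a $T$-invariant projection, and let
$\mu_{Tp}$ be the Brown measure of $Tp$ in the factor $p\cM p$. Brown's formula
for block triangular operators gives
\begin{equation}\label{eq:brown}
\mu_T\ge\tau(p)\,\mu_{Tp}.
\end{equation}
We also use the following result, \cite[Theorems 1.1 and 8.1]{haag}.

\begin{theorem}[Haagerup and Schultz]\label{th:hs}
Let $T$ belong to a finite factor $\cM$.
\begin{enumerate}
\item For every Borel set $\Omega\subset\C$ there is a projection $p\in\cM$ with
$\tau(p)=\mu_T(\Omega)$ that is invariant under every operator commuting with
$T$. If $p\neq0$, then $\mu_{Tp}$ is concentrated on $\Omega$.
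\item If $\mu_T$ is concentrated on $\{|z|\le\rho\}$ and $r>\rho$, then
$\tau(\chi_{(r^m,\infty)}(|T^m|))\to0$ as $m\to\infty$.
\end{enumerate}
\end{theorem}

The second part follows from their theorem that $|T^m|^{1/m}$ converges strongly,
in this situation to an operator of norm at most $\rho$. For matrices, the first
part concerns sums of generalised eigenspaces and the second is the spectral
radius formula.

The joint spectral subspaces in the next proof were first studied by Schultz
\cite{schultz}.

\begin{lemma}\label{lem:split}
Let $T_1,\ldots,T_d\in\cM$ be commuting contractions and $\rho>0$. There are an
injective $\Sigma\in\cM$, mutually orthogonal projections $q_1,\ldots,q_s$ with
sum $1$, contractions $Z_j$ in the linear span of the $q_i$, and operators $R_j$
with $\|R_j\|\le2$, such that:
\begin{enumerate}
\item $T_j\Sigma=\Sigma(Z_j-R_j)$ for all $j$;
\item the $R_j$ commute with each other and with the $q_i$;
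\item the projections $f_{j,m}=\chi_{((2\rho)^m,\infty)}(|R_j^m|)$ satisfy
$\tau(f_{j,m})\to0$ as $m\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Partition the closed unit disc into finitely many Borel sets of diameter at most
$\rho$, called cells. We construct non-zero projections $p_1,\ldots,p_s$,
invariant under all $T_j$, such that
\begin{equation}\label{eq:fill}
\sum_i\tau(p_i)=1,\qquad\bigvee_ip_i=1,
\end{equation}
and such that every $\mu_{T_jp_i}$ is concentrated on a single cell.

Start with the family $\{1\}$ and treat $j=1,\ldots,d$ in turn. For each $p$ in
the current family, apply Theorem \ref{th:hs} to $T_jp$ in $p\cM p$ and to each
cell. Discarding zeros, we obtain projections $p'_a\le p$ that are invariant
under all of $T_1,\ldots,T_d$ and satisfy $\sum_a\tau(p'_a)=\tau(p)$. Let
$p'=\bigvee_ap'_a$. By (\ref{eq:brown}), the measure $\tau(p')\mu_{T_jp'}$
dominates each of the measures $\tau(p'_a)\mu_{T_jp'_a}$. These are concentrated
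on disjoint cells, so $\tau(p')\ge\tau(p)$ and $p'=p$. Replacing each $p$ by the
$p'_a$ therefore preserves (\ref{eq:fill}). By (\ref{eq:brown}) again, it also
preserves the concentration already obtained for $T_1,\ldots,T_{j-1}$.

Let $\zeta_{ij}$ be a point of the cell carrying $\mu_{T_jp_i}$. Choose mutually
orthogonal projections $q_i$ with $\tau(q_i)=\tau(p_i)$, and partial isometries
$v_i$ with $v_i^*v_i=q_i$ and $v_iv_i^*=p_i$. Put
\[
\Sigma=\sum_iv_i,\qquad Z_j=\sum_i\zeta_{ij}q_i,\qquad
R_j=\sum_iv_i^*(\zeta_{ij}-T_j)v_i .
\]
The range of $\Sigma$ contains that of every $p_i$. So it is dense, and $\Sigma$
is injective by (F2). Invariance of $p_i$ gives $T_jv_i=v_i(v_i^*T_jv_i)$, which
implies the first two assertions. The Brown measure of the $i$-th block of $R_j$
is concentrated on $\{|z|\le\rho\}$. The third assertion follows from the second
part of Theorem \ref{th:hs}, applied to each block.
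\end{proof}

\subsection{Translating a shift}

On $\C^k$, with basis $e_0,\ldots,e_{k-1}$, define
\[
Se_a=e_{a-1},\qquad Ne_a=(a+1)e_{a+1},
\]
where $e_{-1}=e_k=0$. Then $[S,N]=1-k\,e_{k-1}e_{k-1}^*$. This truncation of the
canonical commutation relation is familiar from the study of commutators close
to the identity \cite{tao}. If the relation held exactly, conjugation by $e^{rN}$
would translate $S$ by $r$. The next lemma gives the error.

\begin{lemma}\label{lem:pascal}
We have $\|N^c/c!\|\le\binom kc$ for $0\le c\le k$. Moreover, as an identity of
polynomials in $r$,
\begin{equation}\label{eq:pascal}
(S-r)\,e^{rN}-e^{rN}S=-\sum_{c=1}^k\binom kc\,r^c\,e_{k-1}e_{k-c}^* .
\end{equation}
\end{lemma}

\begin{proof}
Since $N^ce_b/c!=\binom{b+c}ce_{b+c}$ for $b+c<k$, and $N^ce_b=0$ otherwise, the
norm bound holds. The $(a,b)$ entry of $e^{rN}$ is $\binom abr^{a-b}$ for
$a\ge b$, and $0$ otherwise. For $a<k-1$, the $(a,b)$ entry of the left-hand side
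of (\ref{eq:pascal}) is
\[
r^{a+1-b}\left[\binom{a+1}b-\binom ab-\binom a{b-1}\right]=0 .
\]
For $a=k-1$ the first term in the bracket is absent, which leaves
$-\binom kbr^{k-b}$. Put $c=k-b$.
\end{proof}

On the span of the $e_b$ with $b\le(1-\gamma)k$, the right-hand side of
(\ref{eq:pascal}) involves only powers $r^c$ with $c\ge\gamma k$. This is the
source of the exponentially small error.

\subsection{Proof of Theorem \ref{th:exact}}

\emph{Step 1: parameters.} Fix $0<\gamma\le1/2$, to be taken small at the end.
Choose $t\in(0,1)$, then $\rho$, and then a positive integer $L$, such that
\begin{equation}\label{eq:par}
t^{\gamma/2}(1+\sqrt t)^{2d}\le\tfrac12,\qquad\rho=\gamma t/2,\qquad
\rho^{-2d/L}\le\tfrac32 .
\end{equation}
Apply Lemma \ref{lem:split} with this $\rho$. As $\Sigma$ is injective, there is
a $\sigma>0$ such that $h=\chi_{[\sigma,\infty)}(|\Sigma|)$ has trace at least
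$1-\gamma$. Only now choose $m$, so large that with $k=Lm$,
\begin{equation}\label{eq:mlarge}
(L+1)^d\sum_j\tau(f_{j,m})\le\gamma,\qquad
\|\Sigma\|\,(3/4)^k\le\gamma^2\sigma/2 .
\end{equation}

\emph{Step 2: a large subspace on which the powers of $R$ are small.} Let $g$ be
the projection onto the intersection of the kernels of the operators
$f_{j,m}R^{m\beta}$, for $1\le j\le d$ and $\beta\in\{0,\ldots,L\}^d$. By (F1)
and (\ref{eq:mlarge}), $\tau(g)\ge1-\gamma$. These operators commute with the
$q_i$, so $g$ commutes with the $q_i$ and hence with the $Z_j$.

The operator $R_j^m$ has norm at most $(2\rho)^m$ on $\ker f_{j,m}$. Induction on
$|\beta|$ therefore gives $\|R^{m\beta}g\|\le(2\rho)^{m|\beta|}$ for
$\beta\in\{0,\ldots,L\}^d$. Any $\alpha\in\{0,\ldots,k\}^d$ can be written as
$m\beta+\alpha'$ with such a $\beta$ and with $0\le\alpha'_j<m$. Then
\[
\|R^\alpha g\|\le2^{|\alpha'|}(2\rho)^{m|\beta|}\le\rho^{-dm}(2\rho)^{|\alpha|}.
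\]
In terms of $\hat R_j=R_j/\gamma$, this reads
\begin{equation}\label{eq:powers}
\|\hat R^\alpha g\|\le\rho^{-dm}\,t^{|\alpha|},\qquad\alpha\in\{0,\ldots,k\}^d .
\end{equation}
Put $\Lambda=\rho^{-dm}(1+\sqrt t)^{dk}$. By (\ref{eq:par}),
\begin{equation}\label{eq:gain}
t^{\gamma k/2}\Lambda^2\le(3/4)^k .
\end{equation}

\emph{Step 3: the intertwiner.} Let $K=k^d$ and work in
$\cM\otimes\M_k^{\otimes d}=\cM\otimes\M_K$. We identify $\cM$ with
$\cM\otimes1_K$. A subscript $j$ on a $k\times k$ matrix means that it acts in
the $j$-th copy of $\M_k$. Let $\pi$ be the projection onto the span of the $e_b$
with $b\le(1-\gamma)k$, and define
\[
P=g\otimes\pi^{\otimes d},\qquad
\Psi=\prod_{j=1}^d\exp(\hat R_jN_j),\qquad
\Phi=\Sigma\Psi P .
\]
The factors of $\Psi$ commute with each other and with the $Z_j$. Also
$\tau(1-P)\le(d+1)\gamma$. The two tuples to be compared are
\[
Y_j=T_j+\gamma S_j,\qquad X^0_j=(Z_j+\gamma S'_j)P,
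\]
where $S'=S+\vartheta\diag(0,1,\ldots,k-1)$ and $0<\vartheta\le1/k$ is chosen
below.

The matrix $S'$ is upper triangular with distinct diagonal entries. Hence the
tuple $(Z_j+\gamma S'_j)_j$ is diagonalisable and leaves $P$ invariant. It
follows that $X^0$ is diagonalisable and that
$\Phi X_j^0=\Sigma\Psi(Z_j+\gamma S_j')P$. All $X_j^0$ and $Y_j$ have norm at
most $c=1+2\gamma$.

\emph{Step 4: most singular values of $\Phi$ are at least $\ell=\sigma/\Lambda$.}
Expand $\Psi^{-1}=\prod_j\exp(-\hat R_jN_j)$ and use (\ref{eq:powers}) and Lemma
\ref{lem:pascal}. This gives
\[
\|\Psi^{-1}g\|\le\rho^{-dm}(1+t)^{dk}\le\Lambda .
\]
Consider the vectors $\xi$ with
\[
(1-P)\xi=0,\qquad(1-g)\Psi\xi=0,\qquad(1-h)\Psi\xi=0 .
\]
By (F1), the projection onto them has trace at least $1-(d+3)\gamma$. For such
$\xi$,
\[
\|\xi\|=\|\Psi^{-1}g\Psi\xi\|\le\Lambda\|\Psi\xi\|
\le\Lambda\sigma^{-1}\|\Sigma\Psi\xi\|=\ell^{-1}\|\Phi\xi\| .
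\]
By (F3), $\tau(\chi_{[\ell,\infty)}(|\Phi|))\ge1-(d+3)\gamma$.

\emph{Step 5: the error is at most $\gamma^2\ell$.} Lemma \ref{lem:split} gives
$Y_j\Sigma=\Sigma\big(Z_j+\gamma(S_j-\hat R_j)\big)$. We may substitute
$r=\hat R_j$ in (\ref{eq:pascal}), and the result is
\begin{multline*}
\big(Y_j\Sigma\Psi-\Sigma\Psi(Z_j+\gamma S_j)\big)P\\
=-\gamma\,\Sigma\sum_{b=1}^k\binom kb\hat R_j^{\,b}\,(e_{k-1}e_{k-b}^*)_j
\prod_{l\ne j}\exp(\hat R_lN_l)\,P .
\end{multline*}
Because $e_{k-b}^*\pi=0$ for $b<\gamma k$, only the terms with $b\ge\gamma k$
survive. Expand the exponentials. Each resulting term is a tensor product of some
$\hat R^\alpha g$ with $k\times k$ matrices. By (\ref{eq:powers}) and Lemma
\ref{lem:pascal}, the whole expression has norm at most
\[
\|\Sigma\|\,\rho^{-dm}(1+t)^{(d-1)k}\sum_{b\ge\gamma k}\binom kbt^b
\;\le\;\|\Sigma\|\,t^{\gamma k/2}\Lambda .
\]
Here we used $t^b\le t^{\gamma k/2}t^{b/2}$ for $b\ge\gamma k$. By
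(\ref{eq:gain}) and (\ref{eq:mlarge}),
\[
\|\Sigma\|\,t^{\gamma k/2}\Lambda\le\frac{\|\Sigma\|(3/4)^k}{\Lambda}
\le\frac{\gamma^2\ell}2 .
\]
Replacing $S_j$ by $S'_j$ in the term $\Sigma\Psi(Z_j+\gamma S_j)P$ adds at most
$\vartheta k\|\Sigma\Psi\|$. For small enough $\vartheta$ we obtain
$\|Y_j\Phi-\Phi X^0_j\|\le\gamma^2\ell$.

\emph{Step 6: conclusion.} Lemma \ref{lem:inter} applies with
$\kappa=(d+3)\gamma$ and yields $W$. The tuple $X_j=WX^0_jW^{-1}/(1+3\gamma)$ is
diagonalisable and consists of contractions. The rescaling costs at most
$3\gamma$, and $\|T_j-Y_j\|\le\gamma$. Therefore
\[
\|T_j\otimes1_K-X_j\|_2\le5\gamma+(2+5\gamma)\big(\sqrt{(d+3)\gamma}+\gamma\big),
\]
which is at most $\eps$ for small $\gamma$. \qed

\section{Almost commuting operators}\label{sec:almost}

We now deduce Theorem \ref{th:main}. As is usual for such problems \cite{fs,hs},
we use the tracial ultraproduct of a sequence of finite factors $\cM_\nu$ along a
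free ultrafilter $\omega$. It consists of the operator norm bounded sequences,
modulo those with $\lim_\omega\|X_\nu\|_2=0$, and it is again a finite factor.
Diagonalisable tuples can be lifted from it.

\begin{lemma}\label{lem:lift}
Let $X$ be a diagonalisable tuple of contractions in the ultraproduct, with $D$
joint eigenvalues, represented by sequences $(X_{j,\nu})_\nu$. For every $s>0$
there are diagonalisable tuples of contractions $X''_\nu$ in $\cM_\nu$, with at
most $D+1$ joint eigenvalues, such that
$\lim_\omega\|X_{j,\nu}-X''_{j,\nu}\|_2\le s$ for all $j$.
\end{lemma}

\begin{proof}
Write $X_j=\sum_a\lambda_{aj}WE_aW^{-1}$, with $W$ positive and invertible, and
with $E_a$ mutually orthogonal projections summing to $1$. By functional calculus
we can represent the $E_a$ by such families $E_{a,\nu}$, and $W$ by positive
$W_\nu$ with $\|W_\nu\|$ and $\|W_\nu^{-1}\|$ bounded. Put
\[
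F_{a,\nu}=W_\nu E_{a,\nu}W_\nu^{-1},\qquad
X'_{j,\nu}=\sum_a\lambda_{aj}F_{a,\nu}.
\]
The tuples $X'_\nu$ are diagonalisable and uniformly bounded, and they represent
$X$.

It remains to restore the norm bound. Since $\|X_j\|\le1$, the projections
$f_{j,\nu}=\chi_{(1+s,\infty)}(|X'_{j,\nu}|)$ satisfy
$\lim_\omega\tau(f_{j,\nu})=0$. Let $g_\nu$ be the projection onto
$\bigcap_{j,a}\ker(f_{j,\nu}F_{a,\nu})$. By (F1), $\lim_\omega\tau(g_\nu)=1$. The
projection $g_\nu$ is invariant under every $F_{a,\nu}$, and so under every
$X'_{j,\nu}$. Summing over $a$ gives $f_{j,\nu}g_\nu=0$, whence
$\|X'_{j,\nu}g_\nu\|\le1+s$. The tuples $X''_{j,\nu}=X'_{j,\nu}g_\nu/(1+s)$ have
the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We claim that some integer $\nu$ has the following property. For every tuple of
contractions $T$ in a finite factor $\cM$ with $\|[T_i,T_j]\|_2\le1/\nu$, there
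are a $K\le\nu$ and a diagonalisable tuple of contractions $X$ in
$\cM\otimes\M_K$, with at most $\nu$ joint eigenvalues, such that
$\|T_j\otimes1_K-X_j\|_2\le\eps/2$ for all $j$.

Suppose not, and for each $\nu$ choose a counterexample $T_\nu$ in a finite
factor $\cM_\nu$. These define commuting contractions $T_j$ in the ultraproduct
$\cM_\omega$. Theorem \ref{th:exact} gives a $K$ and a diagonalisable tuple of
contractions in $\cM_\omega\otimes\M_K$ within $\eps/8$ of $T\otimes1_K$. The
algebra $\cM_\omega\otimes\M_K$ is the ultraproduct of the $\cM_\nu\otimes\M_K$.
By Lemma \ref{lem:lift} with $s=\eps/8$, there are diagonalisable tuples of
contractions $X''_\nu$ with
\[
\lim_\omega\|T_{j,\nu}\otimes1_K-X''_{j,\nu}\|_2\le\eps/4 .
\]
Both $K$ and the number of joint eigenvalues of $X''_\nu$ are bounded
independently of $\nu$. This contradicts the choice of $T_\nu$ for some large
$\nu$, and proves the claim.

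Take $\delta=1/\nu$, $D=\nu+1$ and $k_0=\lceil4\nu/\eps^2\rceil$. Given
$k\ge k_0$, write $k=aK+b$ with $0\le b<K$. Use $a$ copies of the tuple $X$ from
the claim, and the zero tuple on $\cM\otimes\M_b$. The squared error is at most
$\eps^2/4+b/k\le\eps^2/2$.
\end{proof}

\section{The role of the multiplicity}\label{sec:mult}

\subsection{Proof of Theorem \ref{th:lower}}

The examples are square-zero tuples, which also appear in the classical dimension
count for commuting varieties \cite{gur}. We make that count quantitative.

Let $n=2m$ and $n'=kn$, and give $\M_{n'}^d$ the Euclidean norm
$|X|^2=\sum_j\|X_j\|_2^2$. Let $\cV$ be the closure of the set of diagonalisable
tuples. It is an irreducible algebraic variety of dimension $v=n'^2+(d-1)n'$. It
contains every commuting tuple in which $X_1$ has distinct eigenvalues. This is
an open condition, so $\cV$ is a component of the variety of commuting tuples.
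The latter is defined by fewer than $d^2n'^2$ quadrics, and B\'ezout's inequality
\cite{fulton} gives $\deg\cV\le2^{d^2n'^2}$.

For a ball of radius $r$ centred at a point of $\cV$, the $2v$-dimensional volume
of its intersection with $\cV$ lies between $\pi^vr^{2v}/v!$ and $\deg\cV$ times
this number \cite[Chapter 3]{chirka}. Let $0<\eta\le1$, and take a maximal
$\eta$-separated subset of $\cV\cap\{|X|\le2\sqrt d\}$. The balls of radius
$\eta/2$ around its points are disjoint. Comparing volumes, it has at most
\begin{equation}\label{eq:net}
2^{d^2n'^2}\big(1+4\sqrt d/\eta\big)^{2v}
\end{equation}
points.

Now let $C_1,\ldots,C_d$ be $m\times m$ matrices with independent centred complex
Gaussian entries of variance $1/(16m)$, and put
\[
T_j=\begin{pmatrix}0&C_j\\0&0\end{pmatrix}.
\]
These matrices commute. Their norms tend to $1/2$ in probability, so they are
contractions with probability tending to $1$.

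The tuple $T\otimes1_k$ is a Gaussian vector in a subspace of complex dimension
$M=dm^2$. Its orthonormal coordinates are independent, with variance
$1/(32m^2)$. Bounding the density by its maximum, the probability that it lies in
a given ball of radius $2\eta$ is at most
\begin{equation}\label{eq:ball}
\frac{(32m^2\cdot4\eta^2)^M}{M!}\le\big(128e\,\eta^2/d\big)^{dm^2}.
\end{equation}
If the $T_j$ are contractions and $T\otimes1_k$ is within $\eta$ of $\cV$, then
it is within $2\eta$ of a point of the separated set. The probability of this
event is at most the product of (\ref{eq:net}) and (\ref{eq:ball}). The logarithm
of this product, divided by $m^2$, converges as $m\to\infty$ to a limit that is
at most
\[
C-(2d-8k^2)\log(1/\eta),
\]
with $C$ depending only on $d$ and $k$. Since $d>4k^2$, this is negative for
small $\eta$. So for large $m$ there is a tuple of commuting contractions $T$ for
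which $T\otimes1_k$ has distance more than $\eta$ from $\cV$. Take
$\eps=\eta/\sqrt d$. \qed

\subsection{Application to the hyperfinite factor}

The hyperfinite II$_1$ factor $\cR$ is the tracial completion of
$\M_2\subset\M_4\subset\M_8\subset\cdots$. A II$_1$ factor $\cM$ is called McDuff
if $\cM\cong\cM\bar\otimes\cR$, and $\cR$ itself is an example. Such a factor
supplies the multiplicity from within.

\begin{corollary}\label{cor:mcduff}
For every $d$ and $\eps>0$ there is a $\delta>0$ with the following property. If
$T_1,\ldots,T_d$ are contractions in $\cR$, or in any McDuff factor, and
$\|[T_i,T_j]\|_2\le\delta$ for all $i,j$, then the same factor contains commuting
contractions $X_1,\ldots,X_d$ with $\|T_j-X_j\|_2\le\eps$ for all $j$. They can
be chosen simultaneously similar to commuting normal operators with finite
spectrum.
\end{corollary}

\begin{proof}
Let $\delta_0$ and $k_0$ be given by Theorem \ref{th:main} for $\eps/2$, and put
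$\delta=\delta_0/2$. Write the factor as $\cM\bar\otimes\cR$ and let
$\cM_r=\cM\otimes\M_{2^r}$. The trace-preserving conditional expectations $T'_j$
of $T_j$ onto $\cM_r$ are contractions. For large $r$ they satisfy
$\|T_j-T'_j\|_2\le\min(\delta_0/8,\eps/2)$, and then
$\|[T'_i,T'_j]\|_2\le\delta_0$. Apply Theorem \ref{th:main} to $T'$ in $\cM_r$,
with $k=2^{r'}\ge k_0$. The approximants lie in
$\cM_r\otimes\M_k=\cM_{r+r'}$.
\end{proof}

Normalised traces do not see multiplicities. Theorem \ref{th:main} therefore has
a consequence for matrices in which $k$ does not appear.

\begin{corollary}
Let $f$ be a non-commutative polynomial in $d$ variables and their adjoints.
Suppose that $\operatorname{Re}\tau(f(X))\ge0$ for all diagonalisable $d$-tuples
$X$ of contractive matrices, of all sizes. Then for every $\eps>0$ there is a
$\delta>0$ such that $\operatorname{Re}\tau(f(T))\ge-\eps$ for all $d$-tuples $T$
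of contractive matrices, of all sizes, with $\max_{i,j}\|[T_i,T_j]\|_2\le\delta$.
\end{corollary}

\begin{proof}
On tuples of contractions, $X\mapsto\tau(f(X))$ is Lipschitz for $\|\cdot\|_2$,
with a constant depending only on $f$. Moreover
$\tau(f(T\otimes1_k))=\tau(f(T))$. Apply Theorem \ref{th:main}.
\end{proof}

In particular, no polynomial trace inequality can provide a counterexample to
Problem \ref{prob}.

\end{document}
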